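# The costs that admit interior a priori estimates for optimal transport maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brendle, Léger, McCann and Rankin proved a local $C^1$ estimate for optimal diffeomorphisms under the strict Ma–Trudinger–Wang condition. We determine exactly which costs admit such an estimate. It holds if and only if the weak Ma–Trudinger–Wang condition holds, no $c$-segment carries two independent parallel directions of zero curvature, and there are no flat rectangles. We give a similar characterization for the original interior estimate of Ma, Trudinger and Wang. We also prove the quantitative bound of Brendle et al., with the same exponents, when only the averages of the curvature along short segments have a positive lower bound.

## 1. Introduction

### 1.1. Setting

Let $X,\bar X$ be manifolds of dimension $n\ge2$ with fixed auxiliary Riemannian metrics. Let $\Omega\subset X\times\bar X$ be open and $c\in C^\infty(\Omega)$. Put $b=-c$, and assume throughout that $b_{xy}=(b_{i,k})$ is invertible, with inverse $(b^{r,s})$. For $\xi\in T_xX$ and $\eta\in T_y\bar X$ set
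$$\langle\xi,\eta\rangle=b_{i,k}\xi^i\eta^k,\qquad \mathfrak S(\xi,\eta)=(b_{ij,kl}-b_{ij,r}b^{r,s}b_{s,kl})\,\xi^i\xi^j\eta^k\eta^l .$$
Condition **(A3)** says that $\mathfrak S(\xi,\eta)>0$ for all nonzero $\xi,\eta$ with $\langle\xi,\eta\rangle=0$. Condition **(A3w)** asks only for $\mathfrak S\ge0$ on these pairs.

A **$\Lambda$-solution** in an open set $O\subset\Omega$ is a relatively closed set $M\subset O$ that is the graph of a smooth diffeomorphism $F$ between open subsets of $X$ and $\bar X$, such that:

* $M\cap(U\times V)$ is $c$-cyclically monotone whenever $U\times V\subset O$;
* $F$ pushes a density $\rho$ to a density $\bar\rho$, where $\log\rho$, $\log\bar\rho$ and their first two derivatives are bounded by $\Lambda$.

The graph of any optimal diffeomorphism between smooth positive densities, intersected with $O\Subset\Omega$, is a $\Lambda$-solution. Here $\Lambda$ depends only on the densities over the projections of $O$. We study two forms of the bound
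$$|DF|+|(DF)^{-1}|\le C. \tag{1.1}$$

**(P)** *The estimate local in the product.* For every open $O\subset\Omega$, compact $K\subset O$ and $\Lambda$, there is $C$ such that every $\Lambda$-solution $M$ in $O$ satisfies (1.1) on $M\cap K$.

**(S)** *The estimate local in the source.* For every open $U\subset X$, compact $U'\subset U$, compact $K\subset\Omega$ and $\Lambda$, there is $C$ such that every $\Lambda$-solution in $\Omega\cap(U\times\bar X)$ that is contained in $K$ satisfies (1.1) over $U'$.

Clearly (P) implies (S).

### 1.2. Previous results

Ma, Trudinger and Wang [MTW] proved an estimate of type (S) under (A3). Still under (A3), the densities need only be Dini continuous [LTW, R2]. Brendle, Léger, McCann and Rankin [BLMR] proved an estimate of type (P) under (A3), in the explicit form
$$|DF|+|(DF)^{-1}|\le C\kappa^{1-n}\varphi^{2-2n}. \tag{1.2}$$
Here $\varphi$ is a cutoff function on $\Omega$, and $\kappa>0$ bounds $\mathfrak S$ from below on orthogonal unit pairs over its support. The parabolic extension in [BWW] also assumes strict positivity.

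Under (A3w), the known estimates in general dimension use further information. This may be boundary values, convexity of the domains, or strict $c$-convexity of the solution [TW, LT, FKM, GK, JLLS]. The Hölder bounds of [O] use the global structure of a closed manifold. The case $n=2$ is special. Heinz [H] proved (S) for the quadratic cost, and strict convexity is automatic under (A3w) [FL, R1].

In the negative direction, Loeper [Lo] showed that (A3w) is necessary for continuity of optimal maps. Interior estimates are known to fail for particular equations. Examples include Pogorelov's for $n\ge3$ [P], the Heinz–Lewy example (see [Sc]), and the recent ones in [F]. I know of no previous characterization of the costs satisfying (P) or (S).

### 1.3. New results

A **horizontal segment** is a nonconstant curve $\sigma(t)=(x(t),y_0)\in\Omega$, $|t|\le1$, along which $b_y(x(t),y_0)$ is affine in $t$. For fixed $\eta\in T_{y_0}\bar X$, the pairing $\langle\dot x,\eta\rangle$ is then independent of $t$. Under (A3w), define
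$$N(\sigma)=\{\eta:\ \langle\dot x,\eta\rangle=0,\ \ \mathfrak S_{\sigma(t)}(\dot x(t),\eta)=0\text{ for all }t\},$$
$$\kappa(\sigma)=\min\Big\{\frac12\int_{-1}^1\frac{\mathfrak S(\dot x,\eta)}{|\dot x|^2}\,dt:\ |\eta|=1,\ \langle\dot x,\eta\rangle=0\Big\}.$$
The set $N(\sigma)$ is a linear space, and we call its dimension the **nullity** of $\sigma$. The nullity is zero exactly when $\kappa(\sigma)>0$. **Vertical segments** and their invariants are defined by exchanging $x$ and $y$.

A **flat rectangle** is a set $I\times\bar I\subset\Omega$ on which $c(x,y)=f(x)+g(y)$, where $I\times\{y_0\}$ and $\{x_0\}\times\bar I$ are a horizontal and a vertical segment through a common point $(x_0,y_0)$.

**Theorem 1.** *Estimate (P) holds if and only if*

* (a) *$c$ satisfies (A3w);*
* (b) *every horizontal and every vertical segment has nullity at most one;*
* (c) *there is no flat rectangle.*

**Theorem 2.** *Estimate (S) holds if and only if $c$ satisfies (A3w) and every horizontal segment has nullity at most one.*

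The counterexamples that prove necessity are globally optimal diffeomorphisms between two fixed domains. Their log-densities stay bounded in every $C^k$ near the blow-up point. So the characterizations do not depend on the breadth of our notion of solution, or on the choice of the $C^2$ norm.

The constants in Theorems 1 and 2 come from compactness. For nullity zero we have an explicit bound.

**Theorem 3.** *Assume (A3w). For each compact $K\subset\Omega$ and each $\Lambda$ there are $C,d_0>0$ with the following property. Let $\omega\in K$ and $0<d\le d_0$. Suppose that $\kappa(\sigma)\ge\kappa>0$ for all horizontal and vertical segments $\sigma$ of length $d$ in the ball $B(\omega,Cd)$. Then every $\Lambda$-solution in this ball that passes through $\omega$ satisfies*
$$|DF|+|(DF)^{-1}|\le C\kappa^{1-n}d^{2-2n}\quad\text{at }\omega .$$

Under (A3), taking $d$ to be a small multiple of $\varphi(\omega)$ recovers (1.2). We do not track how many derivatives of $c$ enter $C$.

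### 1.4. Examples

Both sides of a flat rectangle have positive nullity, by (2.3) below.

**The inverse-square cost.** The cost $\frac12|x-y|^{-2}$ satisfies (A3w) but not (A3) [TW, KK]. Put $p=b_x=-b_y$. Then $b_{xx}=|p|^{4/3}I-4|p|^{-2/3}p\otimes p$. Take orthogonal unit vectors $\xi$ and $q=b_{xy}\eta$, and let $\alpha=(p\cdot\xi)^2/|p|^2$ and $\beta=(p\cdot q)^2/|p|^2\le1-\alpha$. Differentiating $b_{xx}[\xi,\xi]$ twice in $p$ in the direction $q$ gives
$$\mathfrak S=\tfrac43|p|^{-2/3}\big(1+2\alpha-\tfrac23\beta-\tfrac{16}3\alpha\beta\big)\ge\tfrac49|p|^{-2/3}(1-4\alpha)^2 .$$
Positive nullity would force $\alpha\equiv\frac14$ along a segment. The straight line $p(t)$, for which $\dot p=b_{xx}\dot x$, would then make a constant angle of $30^\circ$ with the radial direction. This is impossible. So (P) holds for this cost in every dimension.

**The condition is not pointwise.** For $b=x\cdot y+|x|^4|y|^2+|x|^2|y|^4$, the whole tensor $\mathfrak S$ vanishes at the origin. Nearby, $\mathfrak S\ge(|x|^2+|y|^2)|\xi|^2|\eta|^2$, so Theorem 3 gives the bound $Cd^{4-4n}$.

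**Nullity one and two.** Let $b=x\cdot y+\frac12|x|^2g(y)$ near the origin. Then $\mathfrak S=|\xi|^2D^2g[\eta,\eta]/(1+x\cdot Dg)$.

* For $g=y_1^4+y_2^2+\dots+y_n^2$, vertical segments have nullity zero and the largest horizontal nullity is one. So (P) holds.
* For $g=|y|^4$ and $n\ge3$, even (S) fails, although (A3) holds off $\{y=0\}$.

**The quadratic cost in the plane** satisfies (a) and (b) but not (c). It satisfies (S) but not (P).

The main step of the proofs is in Section 3. We bend a segment on which the potential is almost flat through nearby segments with the same endpoints. This thickens the sections of the potential in all directions orthogonal to $N(\sigma)$, and we compare the result with an upper bound for their volume.

## 2. Preliminaries

Unless stated otherwise, $C$ depends only on $c$, the metrics, a compact set $K\subset\Omega$ and $\Lambda$. Every local statement has a mirror image with $x$ and $y$ exchanged.

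### 2.1. Coordinates

Around a point of $K$, take product coordinates centred there with $b_{xy}(0,0)=I$, obtained from a finite atlas by affine changes. A **box** is a set $Q_r=\bar B_r\times\bar B_r$. We always take $r$ below a threshold, uniform on $K$, for which:

* $Q_{100r}\subset\Omega$, and $|b_{xy}-I|\le1/100$ there;
* for $(x,y)\in Q_r$ and $r'\le r$, the maps $b_y(\cdot,y)$ and $b_x(x,\cdot)$ take $\bar B_{r'}$ onto uniformly convex sets.

Two points of $Q_{r'}$ with the same $y$ are then joined by a horizontal segment in $Q_{r'}$. Along a horizontal segment $b_{s,k}\ddot x^s=-b_{ij,k}\dot x^i\dot x^j$, and so
$$\frac{d^2}{dt^2}\,b_{yy}(x(t),y)[\eta,\eta]=\mathfrak S(\dot x,\eta).\tag{2.1}$$

As in [FKM, Li], **normal coordinates** at $(x_1,y_1)$ are obtained by replacing $x$ by $b_y(x,y_1)-b_y(x_1,y_1)$, $y$ by $y-y_1$, and $b$ by
$$b(x,y)-b(x,y_1)-b(x_1,y)+b(x_1,y_1).$$
This does not affect solutions, segments or $\mathfrak S$, and it changes distances by at most one percent. In normal coordinates
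$$b(0,y)=0,\qquad b(x,y)=x\cdot y+O(|y|^2),\tag{2.2}$$
and horizontal segments at $y=0$ are straight. We may also rotate $x$ and $y$ simultaneously.

Let $\sigma$ be a segment $\{(te_1,0)\}$ through the origin, and let $y(s)$, $0\le s\le s_0$, be a smooth curve with $y(0)=0$. Then
$$b(te_1,y(s))=0\ \text{ for all }t,s\quad\Longrightarrow\quad \dot y(0)\in N(\sigma).\tag{2.3}$$
Indeed, one $s$-derivative gives $\dot y_1(0)=0$. A second shows that $b_{yy}(te_1,0)[\dot y(0),\dot y(0)]$ is linear in $t$, and (2.1) applies.

In normal coordinates, define $Y$ and $A$ by
$$b_x(x,Y(x,p))=p,\qquad A(x,p)=b_{xx}(x,Y(x,p)).$$
Then $A(x,0)=0$ and $A_p(x,0)=0$. The mirror image of (2.1) says that $A_{ij,p_kp_l}\xi^i\xi^jq_kq_l=\mathfrak S(\xi,b_{xy}^{-1}q)$.

*From now on, except in Section 6.3, we assume (A3w).* Splitting $q$ into parts parallel and orthogonal to $\xi$ shows that the last expression is at least $-C|\xi||q||\xi\cdot q|$. Taylor's formula with integral remainder gives
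$$A[\xi,\xi]\ge-C|\xi||p||\xi\cdot p|,\qquad (p_kA_{p_k}-A)[\xi,\xi]\ge-C|\xi||p||\xi\cdot p|.\tag{2.4}$$

The next lemma is a standard form of Loeper's maximum principle [Lo, KM].

**Lemma 4.** *Let $(x(t),y_0)$ be a horizontal segment in $Q_r$, let $y\in\bar B_r$, and put $m(t)=b(x(t),y)-b(x(t),y_0)$.*

1. *$m\le\max\{m(-1),m(1)\}$.*
2. *If $m$ attains its maximum in $(-1,1)$, then $m$ is constant.*
3. *If $m\le h$, then $|m'(0)|\le C(h-m(0))$.*

*Proof.* In normal coordinates at the midpoint, (2.4) gives $m''\ge-C|m'|$. Hence $m'(t_0)>0$ implies $m'(t)\ge e^{-C(t-t_0)}m'(t_0)$ for $t\ge t_0$. The symmetric statement holds backwards in time if $m'(t_0)<0$. All three claims follow. ∎

### 2.2. Gap functions

A **gap function** on $Q_r$ is a function $\Gamma(x,y)=u(x)+v(y)-b(x,y)$, where
$$u(x)=\max_{y\in\bar B_r}\,[b(x,y)-v(y)],\qquad v(y)=\max_{x\in\bar B_r}\,[b(x,y)-u(x)].$$
Gap functions are nonnegative and uniformly Lipschitz, and they form a compact set under uniform convergence. Write $Z=\{\Gamma=0\}$ and
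$$Z(E)=\{y:(x,y)\in Z\text{ for some }x\in E\}.$$
Every fibre of $Z$ is nonempty.

By Lemma 4(1), $\Gamma$ is quasiconvex along horizontal and vertical segments. In particular, $Z$ contains any such segment whose endpoints it contains. In normal coordinates we write $w=\Gamma(\cdot,0)$. This function has convex sublevel sets, and $\Gamma(\cdot,y)$ differs from $w-b(\cdot,y)$ by a constant.

We say that $\Gamma$ **satisfies (J)** if
$$|E|\le C|Z(E)|\quad\text{for every compact }E\subset\bar B_{r/6}\text{ with }Z(E)\subset\bar B_{r/6},$$
and the mirror inequality holds too.

**Lemma 5.** *Let $M_k$ be $\Lambda$-solutions in a neighbourhood of $Q_r$, each meeting $Q_{r/100}$. There are gap functions $\Gamma_k$ satisfying (J) whose zero sets obey*
$$M_k\cap Q_r\subset Z_k,\qquad Z_k\cap Q_{r/5}\subset M_k.$$
*If $\Gamma_k\to\Gamma$, then $\Gamma$ satisfies (J), and each point of $Z\cap Q_{r/5}$ is a limit of points of $M_k$.*

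*Proof.* Cyclical monotonicity gives $\Gamma_k$ vanishing on $M_k\cap Q_r$, by the Rockafellar–Rüschendorf construction [V, Chapter 5]. We use Minty's parametrization, as in [MPW]. Let $(x,y)$ and $(x',y')$ be zeros of a gap function, with differences $\Delta x,\Delta y$. Then
$$0\le\Gamma(x,y')+\Gamma(x',y)\le\Delta x\cdot\Delta y+\tfrac1{100}|\Delta x||\Delta y|.$$
Hence $|\Delta x+\Delta y|^2\ge0.99(|\Delta x|^2+|\Delta y|^2)$, and $\pi(x,y)=x+y$ is injective on the zero set.

By invariance of domain, $\pi(M_k\cap\operatorname{int}Q_r)$ is open. Its intersection with $B_{r/2}$ is nonempty. That intersection is also relatively closed, because the inequality above puts its preimage in $Q_{0.6r}$. So the image contains $B_{r/2}\supset\pi(Q_{r/5})$, and injectivity gives $Z_k\cap Q_{r/5}\subset M_k$.

If $\omega\in Z\cap Q_{r/5}$, the points $\omega_k\in M_k\cap Q_r$ with $\pi(\omega_k)=\pi(\omega)$ converge to $\omega$, by injectivity of $\pi$ on $Z$.

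If $E$ and $Z_k(E)$ lie in $\bar B_{r/5}$, then $F_k$ is defined on $E$ and $Z_k(E)=F_k(E)$. So $|E|\le C|Z_k(E)|$. For compact $E$, the sets $Z_k(E)$ eventually lie in any given neighbourhood of the compact set $Z(E)$. Thus (J) passes to the limit. ∎

**Lemma 6.** *Let $M_k$ be solutions satisfying (1.1) uniformly in a fixed neighbourhood of $\omega$. Then, near $\omega$, two distinct limits of points of $M_k$ cannot have the same $x$ or the same $y$.*

*Proof.* Let $(x,y),(x',y')\in M_k$ be close to $\omega$. By closedness of $M_k$ and (1.1), $F_k$ continues along the straight line from $x$ to $x'$, with its graph staying in the neighbourhood. Since $M_k$ is a graph, $|y-y'|\le C|x-x'|$. The mirror inequality holds as well, and both pass to the limit. ∎

## 3. Degenerate sections

The first lemma localizes the usual volume bound for sections [C2, FKM, GK].

**Lemma 7.** *Let $\Gamma$ satisfy (J), and take normal coordinates at a point of $Q_{r/10}$. Let $G$ be a compact convex set that lies in the original ball $\bar B_{r/6}$ and contains a ball of radius $\varrho$. If $w\le h$ on $G$ and $h\le r\varrho/C$, then $|G|\le Ch^{n/2}$.*

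*Proof.* By John's lemma, $z+E\subset G\subset z+nE$ for a centred ellipsoid $E\supset B_{\varrho/n}$. Let $x\in z+\frac12E$ and $(x,y)\in Z$. The function $m=b(\cdot,y)-b(x,y)$ satisfies $m\le w-w(x)\le h$ on $G$. By Lemma 4(3),
$$|Dm(x')\cdot\xi|\le C(h-m(x'))\qquad\text{for }x'\in z+\tfrac12E,\ \ \xi\in\tfrac12E.$$
Gronwall's inequality from $x$ to $z$ gives $h-m(z)\le Ch$. Hence $b_x(z,y)=Dm(z)\in ChE^\circ$, where $E^\circ$ is the polar ellipsoid.

The map $b_x(z,\cdot)$ is bi-Lipschitz and vanishes at $0$. So $|y|\le Ch/\varrho\le r/15$, and (J) applies to $z+\frac12E$. It gives $|E|\le Ch^n|E^\circ|\le Ch^n/|E|$. ∎

The next lemma takes the place of the pointwise use of (A3) in [Lo, Li].

**Lemma 8.** *Let $\Gamma$ be a gap function and $\sigma$ a horizontal segment in $Q_{r/10}$. Take normal coordinates at its midpoint in which its endpoints are $x_\pm=\pm\ell e_1$. Let $H=e_1^\perp$, and suppose $w(x_\pm)\le h$.*

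1. *For all small $z\in H\cap N(\sigma)^\perp$ we have $w(z)\le h+C_\sigma|z|^2$, where $C_\sigma$ depends also on $\sigma$.*
2. *Let $a>0$. Suppose that for each $|y|\le r/10$, the horizontal segment $(x(t),y)$ from $x_-$ to $x_+$ satisfies*
$$\int_{-1/2}^{1/2}\mathfrak S(\dot x,\eta)\,dt\ge a|\eta|^2\quad\text{whenever }\langle\dot x,\eta\rangle=0.$$
*Then $w(z)\le h+C|z|^2/a$ for all $z\in H$ with $|z|\le ar/C$.*

*Proof.* The function $(b(x_+,y)-b(x_-,y))/2\ell$ has gradient $e_1+O(|y|)$. Its zero set $\Sigma$ in $\{|y|<r/10\}$ is therefore a smooth hypersurface with $T_0\Sigma=H$.

For $y\in\Sigma$, let $(x(t),y)$ be the horizontal segment from $x_-$ to $x_+$. Then
$$T_y\Sigma=\{\eta:\langle\dot x,\eta\rangle=0\},\qquad \dot x=\ell(e_1+O(|y|)).$$
So $x(t)$ crosses $H$ once, transversally, at a time $\tau=\tau(y)\in(-\frac12,\frac12)$. Call the crossing point $\Theta(y)$. The map $\Theta:\Sigma\to H$ is smooth, $\Theta(0)=0$, and
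$$b_y(\Theta(y),y)=\tfrac{1-\tau}2\,b_y(x_-,y)+\tfrac{1+\tau}2\,b_y(x_+,y).\tag{3.1}$$

Differentiate (3.1) along $\eta\in T_y\Sigma$ and evaluate on $\eta'\in T_y\Sigma$. The term containing $d\tau$ drops out, leaving
$$\langle d\Theta\,\eta,\eta'\rangle=\Big(\tfrac{1-\tau}2b_{yy}(x_-,y)+\tfrac{1+\tau}2b_{yy}(x_+,y)-b_{yy}(\Theta,y)\Big)[\eta,\eta'].$$
This form is symmetric, and by (2.1)
$$\langle d\Theta\,\eta,\eta\rangle=\frac12\int_{-1}^1\big(1+\min(t,\tau)\big)\big(1-\max(t,\tau)\big)\,\mathfrak S(\dot x,\eta)\,dt.\tag{3.2}$$

Since $b(x_+,y)=b(x_-,y)$, quasiconvexity of $w-b(\cdot,y)$ along the segment gives
$$w(\Theta(y))\le h+f(y),\qquad f(y):=b(\Theta(y),y)-b(x_+,y).$$
We have $f(0)=0$. By (3.1), $b_y(\Theta,y)-b_y(x_+,y)$ annihilates $T_y\Sigma$. Therefore
$$|df(\eta)|=|b_x(\Theta,y)\cdot d\Theta\,\eta|\le C|y|\,|d\Theta\,\eta|.\tag{3.3}$$

(1) By (3.2), $d\Theta_0:H\to H$ is symmetric and nonnegative, with kernel $N(\sigma)$. So for small $z\in H\cap N(\sigma)^\perp$ there is $y\in\Sigma$ with $|y|=O(|z|)$ and $\Theta(y)=z+O(|z|^2)$. By (3.3), $f(y)=O(|z|^2)$. The claim follows because $w$ is Lipschitz.

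(2) By (3.2), $|d\Theta\,\eta|\ge a|\eta|/C$, so $\Theta$ is a local diffeomorphism. The path $sz$, $0\le s\le1$, lifts to a path in $\Sigma$ starting at $0$, with speed at most $C|z|/a$. The bound on $|z|$ keeps the lift in $\{|y|\le r/20\}$. Integrating (3.3) along it gives $f\le C|z|^2/a$ at its endpoint. ∎

**Proposition 9.** *Let $\Gamma$ satisfy (J). Suppose $Z\cap Q_{r/10}$ contains a horizontal segment $\sigma=I\times\{y_0\}$ of nullity at most one, with midpoint $(x_0,y_0)$. Let $D=Z(\{x_0\})$. Then $\{x_0\}\times D$ is a vertical segment with $(x_0,y_0)$ in its interior, and $I\times D\subset Z$. In particular, $I\times D$ is a flat rectangle.*

*Proof.* Use the coordinates of Lemma 8. For $y\in D$ we have $\Gamma(\cdot,y)=w-b(\cdot,y)$. Hence $b(\cdot,y)\le0$ on $I$, with equality at the midpoint. By Lemma 4(2), $b(\cdot,y)=0$ on $I$. Thus $I\times D\subset Z$.

The set $D^*=b_x(0,D)$ is compact and convex, and it contains $0$. For $q\in D^*$, applying (2.3) to the curve $Y(0,sq)$ gives $q\in N(\sigma)$. So $D^*$ is a point or a line segment.

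Suppose it is not a segment with $0$ in its interior. Then there is a unit vector $\nu\in H$ with $N(\sigma)\subset\mathbb R\nu$ and $q\cdot\nu\le0$ for all $q\in D^*$. Since $w$ is the maximum of a compact family of smooth functions, its one-sided derivative at $0$ in the direction $\nu$ is $\max_{q\in D^*}q\cdot\nu=0$. Thus $w(s\nu)=o(s)$ as $s\downarrow0$. By Lemma 8(1), we also have $w(z)\le C_\sigma|z|^2$ for small $z$ in the $(n-2)$-dimensional space $H\cap\nu^\perp$.

Fix a large $R$. For all sufficiently small $h$, it follows that $w\le h$ on the convex hull $G$ of the following three sets:

* the segment $I$;
* the ball of radius $\sqrt{h/C_\sigma}$ in $H\cap\nu^\perp$;
* the point $Rh\nu$.

For small $h$, the set $G$ has inradius at least $c_1Rh$ and volume at least $c_1Rh^{n/2}$, where $c_1>0$ is independent of $R$ and $h$. For large $R$, Lemma 7 applies and gives $c_1R\le C$. This is a contradiction. ∎

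## 4. A Pogorelov estimate

The computation below follows [TW, LT]. We include it because we need it on a piece of the graph, with explicit dependence on the scale.

**Lemma 10.** *There is $d_1>0$ with the following property. Let $M$ be a $\Lambda$-solution near $Q_r$, and let $\Gamma$ be a gap function vanishing on $M\cap Q_r$. Let $d<\min(r,d_1)$ and $y_0\in\bar B_d$, and put $w=\Gamma(\cdot,y_0)$. Suppose that $w(x)\ge h>0$ for all $(x,y)\in M\cap\partial Q_d$. Then*
$$|DF|\le C(1+d^2/h)(1-w/h)^{-8}\quad\text{on }M\cap Q_d\cap\{w<h\}.$$

Since $|\det DF|\ge1/C$, a bound for $DF$ also bounds $(DF)^{-1}$.

*Proof.* Take normal coordinates at $(0,y_0)$. For nearby points of $M\cap\operatorname{int}Q_r$,
$$b(x',F(x))-b(x,F(x))\le w(x')-w(x)\le b(x',F(x'))-b(x,F(x')).$$
So $w$ is smooth there, and $Dw=b_x(x,F(x))$. In particular, $|x|+|Dw|\le Cd$ on $M\cap Q_d$.

The matrix $W=D^2w-A(x,Dw)=b_{xy}DF$ is invertible. It is also the Hessian of $\Gamma(\cdot,F(x))$ at a minimum, so it is positive definite. It satisfies
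$$\log\det W=B(x,Dw),\qquad B(x,p)=\log\frac{\rho(x)\det b_{xy}(x,Y(x,p))}{\bar\rho(Y(x,p))},$$
with the densities expressed in these coordinates. The first two derivatives of $B$ are bounded by $C$. Put
$$L=W^{ij}(\partial_{ij}-A_{ij,p_k}\partial_k)-B_{p_k}\partial_k,\qquad \zeta=h-w,\qquad\phi=\tfrac12(|Dw|^2+|x|^2).$$
Let $\beta=\varepsilon_0/d^2$, with $\varepsilon_0$ chosen below.

Maximize $\zeta^8e^{\beta\phi}W[\xi,\xi]$ over $M\cap Q_d\cap\{\zeta\ge0\}$ and $|\xi|=1$. A positive maximum lies in the interior of $Q_d$. Rotate so that $\xi=e_1$ and $W=\operatorname{diag}(\lambda_i)$ there, with $\lambda_1$ largest. Suppose $\lambda_1\ge1$, and set
$$T=\sum_i(\lambda_i+\lambda_i^{-1}),\qquad a_i=\partial_iW_{11}/\lambda_1.$$

Differentiating the equation once gives $Lw_k=O(T)$, and hence $L[A_{11}(x,Dw)]=O(T)$. Differentiating twice gives
$$Lw_{11}=\sum_{i,j}\frac{(\partial_1W_{ij})^2}{\lambda_i\lambda_j}+\lambda_1^2\sum_i\frac{A_{ii,p_1p_1}}{\lambda_i}+O(\lambda_1T).$$
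By (A3w), $A_{ii,p_1p_1}\ge0$ for $i>1$, and the term with $i=1$ is $O(\lambda_1)$. Also $\partial_1W_{1i}=\partial_iW_{11}+O(\lambda_1)$. Consequently
$$L\log W_{11}\ge\sum_{i>1}\frac{2(a_i+O(1))^2-a_i^2}{\lambda_i}-CT\ge\frac12\sum_{i>1}\frac{a_i^2}{\lambda_i}-CT.\tag{4.1}$$

Since $|A|\le Cd^2$ and $\phi_i=\lambda_iw_i+O(d)$, for small $d$ we have
$$L\phi\ge T-CdT\ge\tfrac12T,\qquad\sum_i\phi_i^2/\lambda_i\le Cd^2T.\tag{4.2}$$

By (2.4),
$$L\zeta=-n+\sum_i\frac{(w_kA_{p_k}-A)_{ii}}{\lambda_i}+B_{p_k}w_k\ge-C-Cd\sum_i\frac{|w_i|}{\lambda_i}.$$
Hence
$$8L\log\zeta\ge-\frac C\zeta-Cd^2T-16\sum_i\frac{w_i^2}{\lambda_i\zeta^2}.\tag{4.3}$$

At the maximum, $8w_i/\zeta=a_i+\beta\phi_i$, so $16w_i^2/\zeta^2\le\frac12a_i^2+\frac12\beta^2\phi_i^2$. Use this for $i>1$, and use $|w_1|\le Cd$ for $i=1$. Combining (4.1)–(4.3) gives
$$0\ge\Big(\frac\beta2-C-C\beta^2d^2\Big)T-\frac C\zeta-\frac{Cd^2}{\lambda_1\zeta^2}.$$
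Choose $\varepsilon_0$, and then $d_1$, so small that the bracket is at least $\beta/4$. Then $s=\lambda_1\zeta/d^2$ satisfies $s\le C+C/s$, so $s\le C$.

Allowing also for the case $\lambda_1<1$, the maximum is at most $C(h^8+h^7d^2)$, because $\beta\phi\le C$. The lemma follows. ∎

**Corollary 11.** *In Lemma 5, suppose that $\Gamma_k\to\Gamma$, that $\Gamma(0,0)=0$, and that $Z$ contains no horizontal or vertical segment near the origin. Then, for large $k$, the $M_k$ satisfy (1.1) uniformly in a fixed neighbourhood of the origin.*

*Proof.* Take $d$ small, and let $(x,y)\in Z\cap\partial Q_d$. If $\Gamma(x,0)=0$, then $(0,0)$, $(x,0)$ and $(x,y)$ all lie in $Z$. This gives a segment in $Z\cap Q_d$, which is excluded.

So $\Gamma(x,0)\ge2h$ on the compact set $Z\cap\partial Q_d$, for some $h>0$. For large $k$, we have $\Gamma_k(x,0)\ge h$ on $M_k\cap\partial Q_d$, and $\Gamma_k(x,0)\le h/2$ for $x$ in a fixed neighbourhood of $0$. Apply Lemma 10. ∎

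## 5. Proofs of the estimates

### 5.1. Sufficiency in Theorem 1

Suppose the left side of (1.1) tends to infinity at points $\omega_k\in M_k\cap K$. We may assume $\omega_k\to\omega$. Take a box in $O$ centred at $\omega$, and a subsequential limit $\Gamma$ as in Lemma 5. By (b), (c), Proposition 9 and its mirror image, $Z\cap Q_{r/10}$ contains no horizontal or vertical segment. Corollary 11 gives a contradiction. ∎

### 5.2. Sufficiency in Theorem 2

Suppose (1.1) fails over $U'$ along a sequence $M_k\subset K$. Pass to a subsequence whose closures converge in the Hausdorff distance to a compact set $M_\infty$. By Lemma 5, each point of $M_\infty$ over $U$ is the centre of a box carrying a limit gap function with
$$Z\cap Q_{r/5}=M_\infty\cap Q_{r/5}.$$
The radius $r$ can be chosen uniformly over compact subsets of $U$. By Corollary 11, it suffices to show that $M_\infty$ contains no segments over $U$. In both steps, $b$ is the original function $-c$.

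*Step 1: there are no horizontal segments.* Otherwise, choose two distinct points $x_\pm$, very close together, on the projection of such a segment. The set
$$T=\{y:(x_+,y)\in M_\infty,\ (x_-,y)\in M_\infty\}$$
is compact and nonempty. Let $y_*\in T$ maximize $|b_x(x_+,y)|$.

In a box centred at $(x_+,y_*)$, the horizontal segment joining $(x_\pm,y_*)$ lies in $Z\cap Q_{r/10}$. Let $(x_m,y_*)$ be its midpoint. Proposition 9 gives a vertical segment $(x_m,y(s))$ with $y(0)=y_*$ and $y(s)\in T$ for small $|s|$.

Since $b_x(x_m,y(s))$ is affine in $s$, the curve $q(s)=b_x(x_+,y(s))$ satisfies $\dot q\ne0$ and $|\ddot q|\le C|x_+-x_-|\,|\dot q|^2$. Also $|q|\le C$. If $x_\pm$ were chosen close enough, then $|q(s)|^2$ is strictly convex. This contradicts the choice of $y_*$.

*Step 2: there are no vertical segments.* We use a tilting argument in the spirit of [C1]. Suppose the fibre of $M_\infty$ over some $x_*\in U$ has a connected component $D$ with more than one point. Let $y_*\in D$ maximize $|b_x(x_*,\cdot)|$. Centre a box at $(x_*,y_*)$, and fix a small $d$.

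The set $\{y\in\bar B_d:\Gamma(0,y)=0\}$ is connected by vertical segments, so it equals $D\cap\bar B_d$. Let $\xi$ be the vector dual to $b_x(0,0)$ under the Riemannian metric. By maximality of $y_*$ and injectivity of $b_x(0,\cdot)$,
$$l(y):=\xi\cdot\big(b_x(0,0)-b_x(0,y)\big)>0\qquad\text{for }y\in D\cap\bar B_d,\ y\ne0.$$
Moreover,
$$\Gamma(\varepsilon\xi,y)-\Gamma(\varepsilon\xi,0)=\Gamma(0,y)+\varepsilon\,l(y)+O(\varepsilon^2).$$

If $(x,y)\in Z\cap\partial Q_d$ and $\Gamma(0,y)=0$, then $x=0$ by Step 1. Hence $y\neq0$ and $l(y)>0$. By compactness, we can fix a small $\varepsilon>0$ and a number $h$ such that
$$\Gamma(\varepsilon\xi,0)<h<\Gamma(\varepsilon\xi,y)\qquad\text{for all }(x,y)\in Z\cap\partial Q_d.$$
For large $k$, the mirror image of Lemma 10 applies to $\Gamma_k(\varepsilon\xi,\cdot)$. It gives (1.1) uniformly near the origin. By Lemma 6, $y_*$ is isolated in $D$, a contradiction. ∎

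### 5.3. Proof of Theorem 3

Centre a box at $\omega$, with $r=10\delta$ and $\delta=C_1d$. Choose $C_1$ so that the middle half of any segment in $Q_r$ with endpoints at coordinate distance $\delta$ has Riemannian length at least $d$. For large $C$, the box lies in $B(\omega,Cd)$.

Each such middle half contains a subsegment of length $d$. That subsegment occupies a parameter interval of length at least $1/C$, and on it $|\dot x|\ge d/C$. By (A3w) and the assumption on $\kappa(\sigma)$, the hypothesis of Lemma 8(2) therefore holds with $a=\kappa d^2/C$.

Let $\Gamma$ be given by Lemma 5, and put $h=\varepsilon\kappa^{n-1}d^{2n}$.

*Claim.* If $\varepsilon$ is a small enough constant, then no segment in $Q_\delta$ with endpoints at distance $\delta$ has $\Gamma\le h$ at both endpoints.

By symmetry it suffices to treat a horizontal segment. Put $\varrho=\sqrt{ah}$. Since $\kappa\le C$ and $n\ge2$, we have $h\le C\varepsilon ar^2$. Thus
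$$\varrho\le C\sqrt\varepsilon\,ar,\qquad h\le C\sqrt\varepsilon\,r\varrho .$$
By Lemma 8(2), $w\le Ch$ on the disc $H\cap\bar B_\varrho$. Hence $w\le Ch$ on the convex hull of this disc and the segment. This hull has inradius at least $\varrho/2$, so Lemma 7 gives $d\varrho^{n-1}\le Ch^{n/2}$. Equivalently, $d^2a^{n-1}\le Ch$. This is false for small $\varepsilon$, which proves the claim.

Now let $(x,y)\in M\cap\partial Q_\delta$. If $|x|=\delta$, apply the claim to $(0,0)$ and $(x,0)$. If $|y|=\delta$, apply it to $(x,y)$ and $(x,0)$. In both cases $\Gamma(x,0)>h$. Lemma 10 gives
$$|DF(0)|\le C(1+d^2/h)\le C\kappa^{1-n}d^{2-2n}.$$
The mirror argument gives the same bound for $(DF)^{-1}$. ∎

## 6. Necessity

In Sections 6.1 and 6.2, (A3w) holds, and we use the following existence theorem.

**Theorem** (Trudinger–Wang [TW, Theorems 1.1–1.3 and the accompanying remarks]). *Let $U,V\subset\mathbb R^n$ be smooth bounded domains. Let $b$ be smooth near $\bar U\times\bar V$, with $b_{xy}$ invertible, and assume (A3w). Suppose the maps $b_x(x,\cdot)$ on $\bar V$ and $b_y(\cdot,y)$ on $\bar U$ are injective, with uniformly convex images. Then the optimal map between positive densities of equal mass that are smooth up to the boundary is a smooth diffeomorphism $\bar U\to\bar V$.*

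This theorem applies to boxes. We force singularities by point masses, an idea used for the Monge–Ampère equation in [CY].

**Lemma 12.** *Let $\mu,\bar\mu$ be measures of equal mass on $\bar B_r$. Suppose each is a positive multiple of Lebesgue measure plus finitely many atoms in $B_r$. Let $\Gamma$ be a gap function vanishing on the support of a coupling $\gamma$ of $\mu$ and $\bar\mu$. Suppose $Z$ contains a horizontal segment through $(x_*,y_*)\in\operatorname{int}Q_r$, where neither $x_*$ nor $y_*$ is an atom. Then (P) fails. If $\bar\mu$ has no atoms, then (S) fails.*

*Proof.* Mollify the atoms at scale $1/k$. Let $F_k$ be the resulting optimal diffeomorphisms, with gap functions $\Gamma_k$. Near $x_*$ and $y_*$, the densities are independent of $k$ for large $k$.

Along a subsequence, $\Gamma_k\to\Gamma'$, and the optimal plans converge to a coupling $\gamma'$ with $\int\Gamma'd\gamma'=0$. The difference $\Gamma'-\Gamma$ is a function of $x$ plus a function of $y$. Hence
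$$\int\Gamma'd\gamma=-\int\Gamma\, d\gamma'\le0,$$
so $\Gamma'$ vanishes on the support of $\gamma$. The source potentials of $\Gamma$ and $\Gamma'$ then have the same gradient almost everywhere. Therefore $\Gamma'=\Gamma$.

Let $(x,y)\in Z$ with $x\in B_r$. The function $\Gamma_k(\cdot,y)+|\cdot-x|^2$ has a minimum at points $x_k\to x$, where
$$b_x(x_k,F_k(x_k))-b_x(x_k,y)=2(x-x_k)\to0.$$
Thus $F_k(x_k)\to y$. So the segment near $(x_*,y_*)$ consists of limits of points of the graphs. By Lemma 6, (1.1) fails in every neighbourhood of $(x_*,y_*)$.

If $\bar\mu$ has no atoms, the restrictions of $F_k$ to a small ball around $x_*$ are $\Lambda$-solutions for a fixed $\Lambda$, with graphs in $Q_r$. So (S) fails. ∎

### 6.1. A flat rectangle violates (P)

Shrink the rectangle $I\times\bar I$ around $(x_0,y_0)$ so that it lies in the interior of a box. Let $x_\pm$ and $y_\pm$ be the endpoints of $I$ and $\bar I$. Let $\mu$ give mass $9/20$ to each of $x_\pm$, and spread mass $1/10$ uniformly over $B_r$. Define $\bar\mu$ in the same way using $y_\pm$. Let $\gamma$ be an optimal plan, with gap function $\Gamma$.

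The four corners carry $\gamma$-mass at least $4/5$. Any single row or column of corners carries at most $9/20$. So two opposite corners have positive mass, and $\Gamma$ vanishes at both.

By flatness, $\Gamma=f(x)+g(y)$ on the rectangle, and we may take $\min f=\min g=0$. Then $f(x_\pm)=g(y_\pm)=0$. Quasiconvexity along $I\times\{y_0\}$ and $\{x_0\}\times\bar I$ gives $f=g=0$. So the whole rectangle lies in $Z$. Each of its points therefore lies on a horizontal segment in $Z$. Apply Lemma 12 at an interior point of the rectangle. ∎

### 6.2. A horizontal segment of nullity at least two violates (S)

This also shows that (P) fails. By symmetry, (P) then fails for a vertical segment of nullity at least two as well.

Take a small box in normal coordinates at the midpoint of the segment $\sigma$. Arrange that $\sigma$ contains $\{(te_1,0):|t|\le r\}$ and that $e_2,e_3\in N(\sigma)$. Write $x=(t,z,z')\in\mathbb R\times\mathbb R^2\times\mathbb R^{n-3}$.

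*Step 1: a subsolution.* Following Pogorelov's example, put
$$\Psi=|z|^{4/3}+|z'|^2,\qquad\underline u=\theta(1+t^2)\Psi,$$
with $\theta>0$ small. For $z\ne0$ and small $r$,
$$D^2\underline u\ge\frac\theta C\operatorname{diag}\big(\Psi,\ |z|^{-2/3},\ |z|^{-2/3},\ 1,\dots,1\big).\tag{6.1}$$
Indeed, the diagonal blocks obey this bound. The mixed entries are absorbed because $|\underline u_{tz}|\le C\theta r\Psi^{1/2}|z|^{-1/3}$ and $|\underline u_{tz'}|\le C\theta r\Psi^{1/2}$.

The gradient $p=D\underline u=(p_1,p_z,p_{z'})$ satisfies
$$|p_1|\le C\theta\Psi,\qquad|p_z|\le C\theta\Psi^{1/4},\qquad|p_{z'}|\le C\theta\Psi^{1/2}.$$
So $|A(x,p)|\le C\theta^2\Psi^{1/2}$. We need a better bound for $A_{11}$.

By (2.4), the function $(p_z,p_{z'})\mapsto A_{11}(te_1,(0,p_z,p_{z'}))$ is nonnegative. Its Hessian at $0$ vanishes on the $p_z$-plane, because $e_2,e_3\in N(\sigma)$. Nonnegativity then rules out terms of type $p_zp_{z'}$ and $p_z^3$ in its Taylor expansion. So it is at most $C(|p_z|^4+|p_{z'}|^2)$. Since $|A_p|\le C|p|$ and $|A_x|\le C|p|^2$,
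$$|A_{11}(x,p)|\le C\big(|p_z|^4+|p_{z'}|^2+|p_1||p|+(|z|+|z'|)|p|^2\big)\le C\theta^2\Psi .$$
Thus $|A[\xi,\xi]|\le C\theta^2(\Psi\xi_1^2+\xi_2^2+\dots+\xi_n^2)$.

For small $\theta$, the matrix $D^2\underline u-A(x,D\underline u)$ therefore satisfies (6.1) too, with a larger $C$. Note that $\Psi|z|^{-4/3}\ge1$. Fix $\theta$ so small that also $\underline F=Y(\cdot,D\underline u)$ maps $B_r$ into $B_r$. Then
$$\det D\underline F\ge2\varepsilon\quad\text{on }\{z\ne0\},\ \text{ for some }\varepsilon>0.$$

Let $x\in B_r$ have $z\neq0$. We claim that $x$ minimizes $\underline u-b(\cdot,\underline F(x))$ over $\bar B_r$. Positivity of $D^2\underline u-A$ at a point $x'$ is a coordinate-free property: this matrix is the Hessian of $\underline u-b(\cdot,\underline F(x'))$ at its critical point $x'$. Pass to normal coordinates at $(x,\underline F(x))$. By (2.4), the restriction $m$ of $\underline u-b(\cdot,\underline F(x))$ to any ray from $x$ that misses $\{z=0\}$ satisfies
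$$m''\ge-C|m'|,\qquad m'(0)=0.$$
So $m$ is nondecreasing. Such rays are dense, because $\{z=0\}$ has codimension two. This proves the claim.

The Lipschitz function $y\mapsto\min(\underline u-b(\cdot,y))$ is differentiable almost everywhere. Where it is differentiable, its gradient determines the minimizer. So the area formula gives
$$|\underline F(E\setminus\{z=0\})|\ge2\varepsilon|E|\qquad\text{for open }E\subset B_r.\tag{6.2}$$

*Step 2: the marginals.* Let $x_\pm=\pm\frac r2e_1$ and
$$V_\pm=\{y\in B_r:b(x_\pm,y)>b(x_\mp,y)\}.$$
Both sets have positive measure. Decrease $\varepsilon$ so that $\varepsilon|B_r|<|V_\pm|$.

Adjoin a point $*$ to the source, with $b(*,y)=\max_\pm b(x_\pm,y)$. Transport the measure $\varepsilon\,dx$, together with mass $(1-\varepsilon)|B_r|$ at $*$, optimally to Lebesgue measure on $\bar B_r$. Let $u,v$ be mutually conjugate Kantorovich potentials. Then $u(*)=\max_\pm u(x_\pm)$, and we normalize this value to be $0$.

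By the choice of $\varepsilon$, the point $*$ is coupled with some $y\in V_+$. For this $y$ we have $v(y)=b(x_+,y)$, so $u(x_+)\ge0$. The same argument applies to $x_-$. Hence $u(x_\pm)=0$.

Now replace each pair $(*,y)$ by $(x_\pm,y)$, choosing a sign that attains the maximum. This gives a plan $\gamma$ on $Q_r$ on which the gap function $\Gamma=u+v-b$ vanishes. Its first marginal $\mu$ is $\varepsilon\,dx$ plus atoms at $x_\pm$. Its second marginal is Lebesgue measure.

*Step 3: comparison.* The set $E=\{u<\underline u\}$ is relatively open in $\bar B_r$ and does not contain $x_\pm$. Let $x\in E\cap B_r$ have $z\ne0$, and put $y=\underline F(x)$. If $\Gamma(x',y)=0$, then
$$u(x')-b(x',y)\le u(x)-b(x,y)<\underline u(x)-b(x,y)\le\underline u(x')-b(x',y).$$
So $x'\in E$. Thus all the mass arriving at such points $y$ comes from $E$. By (6.2),
$$2\varepsilon|E|\le\mu(E)=\varepsilon|E|,$$
and $E$ is empty.

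Therefore $u\ge\underline u\ge0$ and $v(0)=-\min u=0$. So $\Gamma(x_\pm,0)=0$, and $Z$ contains the segment joining these two points. Apply Lemma 12 at the origin. ∎

### 6.3. Failure of (A3w) violates (S)

Loeper's discontinuous maps do not by themselves contradict an a priori estimate for smooth solutions. We construct smooth solutions modelled on the Heinz–Lewy example.

Take normal coordinates at a point where (A3w) fails. After a linear change of $x$ and the dual change of $y$, we have $A_{11,p_np_n}(0,0)<0$. So for some $\gamma>0$ and all small $x$ and $p=(p',p_n)$,
$$-A_{11}(x,p)\ge\gamma p_n^2-C|p'|^2.\tag{6.3}$$
Put $g(x,p)=\det b_{xy}(x,Y(x,p))$. Write $x=(x',x_n)$, with $x'=(t,z)\in\mathbb R\times\mathbb R^{n-2}$.

*Step 1: a partial Legendre transform.* Given $\psi(x',s)$, set
$$x=(x',-\psi_s),\qquad p=(\psi_{x'},s),\qquad\alpha=-\psi_{ss},\qquad\nu=(\psi_{x's},1),$$
$$\Pi=\operatorname{diag}(\psi_{x'x'},0)-A(x,p),\qquad\Pi'_{ij}=\Pi[e_i-\nu_ie_n,\ e_j-\nu_je_n]\quad(i,j<n).$$
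Where $\alpha>0$, the function $u(x)=\psi+sx_n$ satisfies $Du=p$ and
$$W:=D^2u-A=\Pi+\frac{\nu\otimes\nu}\alpha,\qquad\det W=\det\Pi+\frac{\det\Pi'}\alpha .$$
The equation $\det W=g$ thus becomes
$$e:=\alpha\,(g-\det\Pi)-\det\Pi'=0.$$

Prescribe the Cauchy data
$$\psi(x',0)=\psi^0:=\varepsilon t^2+\tau(1+t^2)|z|^2,\qquad\psi_s(x',0)=0.$$
Here $\tau>0$ is a small fixed number, and $\varepsilon\ge0$ is a parameter. Near the origin, $g-\det\Pi$ is close to $1$, and $\psi_{ss}$ enters $e$ only through $\alpha$. So the equation $e=0$ recursively determines all $s$-derivatives of $\psi$ at $s=0$. They are smooth functions of $(x',\varepsilon)$ on a fixed neighbourhood of the origin.

By Borel's lemma, there is a smooth function $\psi(x',s,\varepsilon)$ with these derivatives. For this $\psi$, the error $e$ vanishes to infinite order on $\{s=0\}$.

*Step 2: ellipticity.* Put $\varrho^2=\varepsilon+|z|^2+s^2$. If a smooth function is $O(\varrho^k)$, then its $t$-derivative is $O(\varrho^k)$, and its $z$- and $s$-derivatives are $O(\varrho^{k-1})$. This follows from Taylor's formula in $(z,s,\varepsilon)$.

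Since $\psi=O(\varrho^2)$, we obtain $A=O(\varrho^2)$, $\psi_{tt}=O(\varrho^2)$ and $\psi_{tz}=O(\varrho)$. So $\det\Pi'=O(\varrho^2)$, and hence $\alpha=O(\varrho^2)$. Integrating twice in $s$ gives $\psi=\psi^0+O(\varrho^4)$.

Using this expansion and (6.3), we find for $1<j,k<n$ that
$$\Pi'_{11}\ge2\varepsilon+(2\tau-C\tau^2)|z|^2+\gamma s^2-O(\varrho^4),$$
$$\Pi'_{1j}=4\tau tx_j+O(\varrho^2),\qquad\Pi'_{jk}=2\tau(1+t^2)\delta_{jk}+O(\varrho^2).$$
The displayed constant $C$ is independent of $\tau$. Fix $\tau\le1/C$, and then shrink the neighbourhood. On it, $\Pi'$ is positive definite, and both $\det\Pi'$ and $\alpha$ are comparable to $\varrho^2$.

Let $\varepsilon>0$. Then $\det W=g-e/\alpha>0$, and $W$ is positive definite on the hyperplane $\nu^\perp$. So $W>0$.

We have $\partial x_n/\partial s=\alpha\ge s^2/C$, and $x_n=0$ at $s=0$. Hence $u=u_\varepsilon$ is defined on a ball independent of $\varepsilon$, and
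$$u_\varepsilon(0)=0,\qquad|Du_\varepsilon(x)|\le C|x|^{1/3},\qquad\partial_{nn}u_\varepsilon(0)=\frac1{\alpha(0)}\ge\frac1{C\varepsilon}.\tag{6.4}$$

The Jacobian of $Y(\cdot,Du_\varepsilon)$ is $1-e/(\alpha g)$. Each $x$-derivative of $e/(\alpha g)$ is a smooth function vanishing to infinite order at $s=0$, divided by a power of $\alpha\ge s^2/C$. So on a fixed small ball, this Jacobian is close to $1$ and bounded in every $C^k$, uniformly in $\varepsilon$.

*Step 3: an optimal diffeomorphism.* Fix a small $\delta>0$. By (6.4), we can take $R$ so small that $|Du_\varepsilon|\le\delta/10$ on $\bar B_R$. Let $\chi$ be a smooth convex function with $\chi(a)=\max(a,0)$ for $|a|\ge\delta R/10$. Put
$$u^0=\frac\delta{2R}\Big(|x|^2-\frac{R^2}2\Big),\qquad\tilde u=u_\varepsilon+\chi(u^0-u_\varepsilon).$$
Then $\tilde u=u_\varepsilon$ on $B_{R/4}$, and $\tilde u=u^0$ near $\partial B_R$. Write $\vartheta=\chi'(u^0-u_\varepsilon)\in[0,1]$. Since $A$ is Lipschitz, for small $R$ we have
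$$D^2\tilde u-A(x,D\tilde u)\ge(1-\vartheta)W+\vartheta(\delta/R-C)I>0.$$
Hence $F_\varepsilon=Y(\cdot,D\tilde u)$ has positive Jacobian.

Near $\partial B_R$, the map $F_\varepsilon$ agrees with $F^0=Y(\cdot,Du^0)$. Every function $u^0-b(\cdot,y)$ is strictly convex, so $F^0$ is a diffeomorphism of $\bar B_R$ onto the closure of a domain $V\ni0$. By degree theory, $F_\varepsilon$ is also a diffeomorphism from $B_R$ onto $V$.

Let $y\in V$. Near $\partial B_R$, the function $\tilde u-b(\cdot,y)$ agrees with a strictly convex function that has an interior critical point. So it has no minimum on $\partial B_R$. Its minimum is therefore attained at its only critical point, $F_\varepsilon^{-1}(y)$. This proves that $F_\varepsilon$ is optimal from $\det DF_\varepsilon\,dx$ to Lebesgue measure on $V$.

On $B_{R/4}$ and $V$, the log-densities are uniformly bounded in every $C^k$, and the graphs lie in a fixed compact subset of $\Omega$. But $|DF_\varepsilon(0)|\to\infty$ as $\varepsilon\to0$, by (6.4). So (S) fails, and hence so does (P). ∎

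This completes the proofs of Theorems 1 and 2.
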